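# The skein-valued multiple cover formula for bordered curves of every topological type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ekholm and Shende computed the contributions of the multiple covers of a model annulus and of a disc to the skein-valued count of holomorphic curves in a Calabi–Yau 3-fold. We prove a multiple cover formula for curves of any genus and any positive number of boundary components, under a positivity condition on the normal Cauchy–Riemann operator. Every bordered Riemann surface has an embedding satisfying this condition. The proof lets the boundary of a curve cross itself, and separates the covers of the newborn curve from all other curves by a projection of Hecke algebras.

## 1. Introduction

Put $z=q^{1/2}-q^{-1/2}$. For a partition $\lambda$, let $\lambda'$ be its transpose, $c(\lambda)$ the sum of the contents of its boxes, and
$$H_\lambda=\prod_{\square\in\lambda}\bigl(q^{h(\square)/2}-q^{-h(\square)/2}\bigr),$$
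where $h$ is the hook length. Let $W_\lambda$ be the usual basis of the positive HOMFLYPT skein of the solid torus.

### Previous results

The main theorem of [ES4] says that the covers of a totally isolated copy of a model annulus contribute $\sum_\lambda\gamma^{|\lambda|}W_\lambda\otimes W_\lambda$, where $\gamma$ is a signed monomial in the framing variables. The toric disc was computed in [ES3]. These two formulas are the building blocks of later computations such as [ELN].

For closed curves, local contributions in every genus were computed by Bryan and Pandharipande [BP]. Ionel and Parker [IP] realised them by "elementary clusters". Open amplitudes of the same shape were predicted in physics [AOSV]. Nakamura [N] studied formal skein-valued series for all topological types by algebraic methods.

I know of no computation of the skein-valued contribution of a bordered curve with $\chi<0$. Chauhan et al. [C+, §3.2] recently conjectured that every Riemann surface embeds in some Calabi–Yau 3-fold, with boundary on a union of solid tori, so that its covers are isolated and have a partition function given by a closed formula.

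### The new result

Let $X$ be a symplectic Calabi–Yau 3-fold and $L$ an oriented spin Lagrangian of Maslov class zero. Let $J$ be standard near $L$, meaning that there $(X,L,J)$ is locally $(\mathbb C^3,\mathbb R^3,i)$. Let $C$ be a compact connected embedded $J$-holomorphic curve of genus $g$ with
$$C\cap L=\partial C=K_1\sqcup\dots\sqcup K_\ell,\qquad \ell\ge1,\qquad \chi=2-2g-\ell .$$
By reflection, $C$ extends to a slightly larger open surface $C^+$, with canonical bundle $\Omega$. Let $\tau$ be a positive real-analytic tangent field on $\partial C$. Let $N$ be the normal bundle of $C$ and $D$ its normal Cauchy–Riemann operator. Let $F\subset N|_{\partial C}$ be the normal bundle of $\partial C$ in $L$, oriented so that $\tau\oplus F$ is positive.

Call $C$ *super-rigid* if, for every branched cover $\phi:(\Sigma,\partial\Sigma)\to(C,\partial C)$, the operator $\phi^*D$ is injective on sections with boundary values in $F$.

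**Definition.** A super-rigid curve $C$ is *elementary* if there are a holomorphic line bundle $E$ on $C^+$ and an identification $N=E\oplus(E^{-1}\otimes\Omega)$, written $\xi=(w,\zeta)$, with the following properties. We have $D=\bar\partial-B$, where $B=(B_1,B_2)$ is a real-linear bundle map vanishing near $\partial C$, and

* **(E1)** the 2-form $P(\xi)=\operatorname{Im}(B_1\xi\wedge\zeta+w\,B_2\xi)$ is nonnegative for all $\xi\in N$;
* **(E2)** $\operatorname{Im}(w\,\zeta(\tau))\le0$ for all $\xi\in F$.

For a solution $\xi$ on a branched cover, Stokes' theorem gives
$$0\le\int_\Sigma\phi^*P(\xi)=\int_{\partial\Sigma}\operatorname{Im}\phi^*(w\zeta)\le 0.\tag{1}$$
By unique continuation, super-rigidity therefore follows from (E1) and (E2) as soon as either form is definite at one point. This is a bordered version of the vanishing mechanism in [IP].

Identify $\bar E^{-1}$ with $E$ by a Hermitian metric, and define
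$$\iota:F\to E,\qquad \iota(w,\zeta)=w-i\,\overline{\zeta(\tau)} .$$
By (E2), $|\iota\xi|^2\ge|w|^2+|\zeta(\tau)|^2$, so $\iota$ is an isomorphism of real bundles. Put $\lambda^{(j)}=\lambda$ if $\iota$ preserves orientation along $K_j$, and $\lambda^{(j)}=\lambda'$ otherwise. Let $\nu$ be the framing of $\partial C$, and let $k$ be the signed number of zeros of a section of $E$ over $C$ extending $\iota(\nu)$.

**Theorem 1.** *Let $C$ be elementary. In each degree and Euler characteristic, the covers of $C$ form an open and closed subset of the moduli space. Their total contribution to the skein-valued count is*
$$\boxed{\ \sum_\lambda\gamma^{|\lambda|}\;q^{-(k+\chi/2)\,c(\lambda)}\;H_\lambda^{\,2g-2+\ell}\;W_{\lambda^{(1)}}(K_1)\otimes\dots\otimes W_{\lambda^{(\ell)}}(K_\ell).\ }\tag{2}$$
*Here $\gamma=\varepsilon(C)\,a^{\operatorname{lk}(C)}$, where $\varepsilon(C)=\pm1$ is the sign of $C$ and $\operatorname{lk}(C)$ is its linking number with $L$.*

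If $L$ is disconnected, $a^{\operatorname{lk}}$ is a monomial with one variable for each component.

**Corollary 2.** *Every compact connected bordered Riemann surface $C$ embeds in a noncompact Kähler 3-fold with trivial canonical bundle, with boundary on $\ell$ disjoint Lagrangian solid tori, so that all nonconstant compact holomorphic curves are covers of $C$. For suitable orientations and framings, the partition function is*
$$\sum_\lambda\gamma^{|\lambda|}\bigl(q^{c(\lambda)/2}H_\lambda\bigr)^{2g-2+\ell}\,W_\lambda^{\otimes\ell}.$$

*Proof.* Take a neighbourhood of the zero section of $\mathcal O\oplus\Omega$ over $C^+$, and let $L$ be its intersection with
$$F_0=\{\zeta(\tau)=-i\bar w\}\quad\text{over }\partial C .$$
Choose a conformal metric that, near $\partial C$, is Euclidean in a holomorphic coordinate $s$ with $\tau=\partial_s$. The form $dA+\frac i2\partial\bar\partial(|w|^2+\|\zeta\|^2)$ is Kähler near the zero section and vanishes on $L$. Here $B=0$ and the form in (E2) is $-|w|^2$. The fibres contain no nonconstant curves, so by (1) every curve lies in the zero section. Apply Theorem 1 with $k=0$. ∎

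This gives embeddings with the isolation properties asked for in [C+], for all bordered surfaces, and computes their partition functions. I have not compared (2) term by term with the expression proposed there.

**Remarks.**

1. The model annulus of [ES4] has $N=\mathbb C^2$, $D=\bar\partial$, and boundary conditions $\mathbb R^2$ and $i\mathbb R^2$. It is elementary, with $w=\xi_1+i\xi_2$ and $\zeta=(\xi_1-i\xi_2)\,ds$. The formula of [ES4] is the case $\chi=k=0$, $\lambda^{(j)}=\lambda$ of (2). We do not require $C$ to lie near $L$, or other curves to stay away from it. Our proof uses neither the annulus formula nor the disc formula.
2. Being elementary is no topological restriction. For any embedded $C$, the pairs $(N,F)$ and $(\mathcal O\oplus\Omega,F_0)$ both have Maslov index $-2\chi$. So they are isomorphic, holomorphically near $\partial C$. A $C^0$-small change of $J$ near $C$, supported away from $L$, then makes $B=0$. We do not assert (2) for arbitrary normal operators.
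3. At leading order in $z$, (2) becomes Frobenius' character formula for the unbranched covers of $C$.

Comparing multiple covers across a boundary crossing is an idea used for discs in [EKL, N]. In general a crossing creates many curves besides the covers of the glued curve. The main point here is that all these other curves are *layered* (Proposition 10), and that one linear map kills every layered boundary (Lemma 4).

## 2. The curve count

Theorem 1 is a statement about the count constructed in [ES1, ES2], with the orientations verified in [P]. As in [ES4], we take that construction as given and apply it on open subsets. The symplectic form serves only to bound area and to recognise components of area zero, so we ask only that it tame $J$.

Fix a relative homology class and an integer $\chi_0$. Let $\mathcal M$ be the space of stable maps in this class with $\chi\ge\chi_0$. Domains may be disconnected, but no connected component is mapped to a point. When $\mathcal M$ is compact, we use the following properties.

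**(F1) Perturbation** [ES2, Theorem 1.1]. There are arbitrarily small multivalued perturbations, vanishing in a fixed neighbourhood of $L$, whose bare solutions are finitely many embedded curves $u$ with rational weights. (Bare means having no component of area zero.) The solutions lie near $\mathcal M$: in $C^0$, and in $C^1$ away from nodes. The count is
$$\sum_u\operatorname{wt}(u)\,z^{-\chi(u)}a^{\operatorname{lk}(u)}\langle\partial u\rangle .$$
The framing of $\partial u$ comes from a vector field $\nu$ on $L$. The linking number comes from a 4-chain with boundary $2L$ that leaves $L$ along $\pm J\nu$. Each term is unchanged when these data are deformed [ES1, §2].

**(F2) Invariance** [ES1; ES2, §10]. Suppose we change the perturbation, or deform $J$ so that the union of the spaces $\mathcal M$ is compact. Then, modulo the skein relations, the count changes only by a combination of terms $z^na^m\langle\text{link}\rangle$ with $n>-\chi_0$.

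**(F3) Locality** [ES4, Lemma 2.5 and its proof]. An open and closed part of $\mathcal M$ may be counted in any neighbourhood of its image. Maps with disjoint images may be perturbed independently, so their contributions multiply.

**(F4) Signs** (see [So, §2]). A regular curve has total weight $\pm1/|\mathrm{Aut}|$. Changing the spin structure by $e\in H^1(L;\mathbb Z/2)$ multiplies weights by $(-1)^{e(\partial u)}$. Reversing the orientation of a component of $L$ multiplies them by $-1$ for each boundary circle on that component.

## 3. Hecke algebras

Let $R=\mathbb Q[[\hbar]]$ and $q=e^\hbar$. Let $\mathcal H_n$ be the Hecke algebra over $R$. It is generated by the positive crossings $T_i$, with $T_i-T_i^{-1}=z$, and has the basis $T_\pi$, $\pi\in S_n$. Strands run upwards, and $gh$ means $g$ on top of $h$. We use these standard facts (see [AM]).

* $\mathcal H_d=\prod_{|\lambda|=d}\operatorname{End}(M_\lambda)$. The closure of $b$ in the solid torus is $\hat b=\sum\operatorname{tr}_{M_\lambda}(b)\,W_\lambda$. We put $\Lambda_d=\bigoplus_{|\lambda|=d} RW_\lambda$, and write $e_\lambda$ for a rank one idempotent in $\operatorname{End}(M_\lambda)$.
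* The full twist acts on $M_\lambda$ by $q^{c(\lambda)}$.
* In $S^3$, $\langle W_\lambda\rangle=H_\lambda^{-1}\prod_\square(aq^{c(\square)/2}-a^{-1}q^{-c(\square)/2})$.

Divide $2d$ strands into a left and a right block of $d$ strands each. Define
$$\mathcal E:\mathcal H_{2d}\to\mathcal H_d\otimes\mathcal H_d$$
by $\mathcal E(T_\pi)=T_\pi$ for $\pi\in S_d\times S_d$ and $\mathcal E(T_\pi)=0$ otherwise. This is a map of $\mathcal H_d\otimes\mathcal H_d$-bimodules, because each double coset spans a sub-bimodule. Let $\beta\in\mathcal H_{2d}$ be the positive crossing of the two blocks.

**Lemma 3.** *The element $\mathcal E(\beta^{-1})$ acts as zero on $M_\lambda\otimes M_\mu$ for $\lambda\ne\mu$. On $M_\lambda\otimes M_\lambda$ it acts as the flip multiplied by*
$$\kappa_\lambda=(-1)^dq^{-c(\lambda)/2}H_\lambda .$$

*Proof.* We have $(g\otimes g')\beta^{-1}=\beta^{-1}(g'\otimes g)$, so $\mathcal E(\beta^{-1})$ satisfies the same relation. This proves everything except the value of $\kappa_\lambda$.

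Let $\theta_n:\mathcal H_n\to R$ be the coefficient of the identity, which is a trace. Then
$$\theta_n(b)=(-za)^n\langle\hat b\rangle\big|_{a=0}.$$
This follows by induction from $\mathcal H_{n+1}=\mathcal H_n\oplus\mathcal H_nT_n\mathcal H_n$: the right side acquires a factor $1-a^2$ on the first summand and $-za^2$ on the second. In particular
$$\vartheta_\lambda:=\theta_d(e_\lambda)=z^dq^{-c(\lambda)/2}/H_\lambda .$$

The closure of $\beta^{-1}(e_\lambda\otimes1)$ is the $\lambda$-coloured unknot with one negative curl. Its value is $a^{-d}q^{-c(\lambda)}\langle W_\lambda\rangle$, so
$$\theta_{2d}\bigl(\beta^{-1}(e_\lambda\otimes1)\bigr)=(-z)^dq^{-c(\lambda)}\vartheta_\lambda .$$
Since $\theta_{2d}=(\theta_d\otimes\theta_d)\circ\mathcal E$, the left side also equals $\kappa_\lambda\vartheta_\lambda^2$. Solve for $\kappa_\lambda$. ∎

For the rest of this section set $a=q^d$. Every framed tangle with $n$ inputs at the bottom and $n$ outputs at the top then defines an element of $\mathcal H_n$.

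Call a tangle with $2d$ inputs *layered* if it is the union of a front tangle and a back tangle, the first passing entirely over the second, and the front tangle has more inputs in the left block than outputs in the left block.

**Lemma 4.** *If $T$ is layered, then $\mathcal E(T)=0$.*

*Proof.* Some front strand runs from the left input block to the right output block. Switch crossings in the front tangle until this strand is unknotted and passes over everything else. The correction terms are layered tangles with fewer crossings. By induction we may therefore assume that $T$ has such a strand.

Multiply on both sides by braids in $\mathcal H_d\otimes\mathcal H_d$ that carry the ends of this strand, over the others, to input $1$ and output $2d$. The result is $T_{2d-1}\cdots T_1\,b$, with $b$ a combination of elements $T_\pi$ such that $\pi(1)=1$. Lengths add in each such product. So we get a combination of elements $T_{\pi'}$ with $\pi'(1)=2d$, and $\mathcal E$ kills these. ∎

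The next lemma is the usual argument for cutting a skein module along discs.

**Lemma 5.** *Let $Y$ be a ball with $n\in\{1,2\}$ handles running from its top to its bottom. Let $\varphi$ be an $R$-linear map from $\mathcal H_{nd}$ to an $R$-module, unchanged when an element of $\mathcal H_d$ is slid around a handle. Then there is an $R$-linear map $\Phi$ on the span of all framed links in $Y$ that respects isotopy and the skein relations, and sends the closure of $b\in\mathcal H_{nd}$ to $\varphi(b)$.*

*Proof.* Use the Reshetikhin–Turaev functor [RT] for the vector representation $V$ of $U_\hbar(\mathfrak{gl}_{2d})$. It satisfies the skein relations with $a=q^d$, and $\operatorname{End}(V^{\otimes m})=\mathcal H_m$ for $m\le2d$ [J].

A tensor product $A$ of copies of $V$ and $V^*$ is a direct sum of highest weight modules. Let $e_A$ project onto the isotypic components that occur in $V^{\otimes d}$. This projection is natural in $A$. We can write $e_A=\sum_r i_rp_r$ with $p_r:A\to V^{\otimes d}$ and $i_r:V^{\otimes d}\to A$.

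Cut a link along the co-core of each handle to obtain a tangle $T$. Put $\Phi=\sum_r\varphi(p_rTi_r)$, with one such sum for each handle. For $f:A'\to A$, naturality gives $p_rf=\sum_s(p_rfi'_s)p'_s$. Sliding $p_rfi'_s\in\mathcal H_d$ around the handle gives
$$\sum_r\varphi(p_r\,fT'\,i_r)=\sum_s\varphi(p'_s\,T'f\,i'_s).$$
So $\Phi$ is independent of choices and unchanged when a tangle moves through a cut. These moves and isotopies in the ball generate all isotopies. ∎

## 4. Local contributions

Identify a neighbourhood of an embedded curve $C$ with a neighbourhood of the zero section of $N$ over $C^+$. We arrange that $L=F$, that the identification is complex linear to first order along $C$, and that it is holomorphic near $\partial C$ and over $C^+\setminus C$. To get the last property, complexify a real-analytic tubular neighbourhood of $\partial C$ in $L$. Call the result a *germ*.

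Near the zero section, a germ is tamed by $dA+\frac12d\langle i\xi,\nabla\xi\rangle$. This form vanishes on $L$ if $F\perp iF$ and the unitary connection $\nabla$ preserves $F$.

Pull $J$ back by fibrewise multiplication by $s\in(0,1]$. This family of germs extends smoothly to $s=0$. The limit is the *linear germ*, in which the projection is holomorphic and the holomorphic sections are the solutions of $D\xi=0$.

**Lemma 6.** *Fix $d$, $\chi_0$ and a compact family of super-rigid germs. In a sufficiently small disc bundle, every stable map of degree $d$ with $\chi\ge\chi_0$ has image $C$.*

*Proof.* No curve projects beyond $C$, because there the projection is holomorphic of degree zero. Suppose there are counterexamples whose maximal distance from the zero section tends to $0$. Dilate the fibres so that this distance becomes a fixed small $\delta>0$.

Along a subsequence, the almost complex structures converge to a linear germ. Area is bounded by the degree. Gromov compactness gives a stable map in the linear germ that reaches distance $\delta$ and has positive degree on each connected component. Its components in fibres are constant. Its other components lie in the zero section by super-rigidity. This is a contradiction. ∎

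This proves the first assertion of Theorem 1.

Let $u$ be a perturbed solution near the degree $d$ covers. By (F1), its projection to $C^+$ is holomorphic over a collar of $\partial C$. The projection has degree $d$ on one side of $\partial C$ and $0$ on the other. No component lies in a fibre over the collar, since it would have area zero. By the open mapping theorem and the Hopf lemma, $\partial u\to\partial C$ is an orientation-preserving covering.

Thus $\partial u$ is a closed $d$-strand braid $b_j(u)$ around each $K_j$. Trivialise $F$ by the framing and put
$$Z_d(C)=\sum_u\operatorname{wt}(u)\,z^{-\chi(u)}\;\widehat{b_1(u)}\otimes\dots\otimes\widehat{b_\ell(u)} .$$

Near $\partial C$, deform $\nu$ to be tangent to the fibres and constant on each, and deform the 4-chain to lie over $\partial C$. The braids then have the blackboard framing. Intersections with the 4-chain occur away from the boundary, where $u$ has degree $d$ over $C$. Hence $\operatorname{lk}(u)=d\operatorname{lk}(C)$, and the degree $d$ contribution is $a^{d\operatorname{lk}(C)}Z_d(C)$.

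By (F2) and Lemma 5, applied to $\varphi(b)=\hat b$, the element $Z_d(C)$ is well defined modulo $\hbar^{1-\chi_0}$. Letting $\chi_0\to-\infty$ defines $Z_d(C)\in\Lambda_d^{\otimes\ell}[\hbar^{-1}]$. By Lemma 6 it is constant in families of super-rigid germs.

Call an elementary curve *positive* if $\iota$ preserves orientation along every $K_j$.

**Proposition 7.** *For positive elementary curves, $\varepsilon(C)^dZ_d(C)$ depends only on $(g,\ell,k)$. If (2) holds for one elementary curve of type $(g,\ell)$, then it holds for all of them.*

*Proof.* By the Oka principle on $C^+$, we can trivialise $E$ holomorphically so that $\iota(\nu)$ has winding numbers $(k,0,\dots,0)$. Deform the germ to its linear germ.

Choose a function $\rho\ge0$, not identically zero, supported in the interior of $C$. Put
$$B_\rho(w,\zeta)=(\rho\,\bar\zeta,\ i\rho\,\bar w\,dA).\tag{3}$$
Its form $P=\rho\,(\operatorname{Im}\bar\zeta\wedge\zeta+|w|^2dA)$ is positive definite where $\rho>0$. By (1), the segment from $B$ to $B_\rho$ consists of super-rigid operators.

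For $f,f'\in F_0$, the form in (E2) takes the value $|f'|^2-|f|^2$ at $f+if'$, where $|f|$ is the modulus of the $w$-component. Hence $F=\{f+iAf\}$ for an endomorphism $A$ of $F_0$ with $\|A\|\le1$. Replace $A$ by $sA$ with $0\le s<1$. The form is negative definite on these planes, so they are totally real. This deforms $F$ to $F_0$ through real-analytic boundary conditions satisfying (E2).

The remaining choices are $\rho$, $dA$, $\tau$ and the complex structure of $C$, and they form a connected space. By (F4), a change of spin structure multiplies $Z_d$ and $\varepsilon^d$ by the same sign. This proves the first assertion.

For the second, we check that (2) is compatible with changes of framing and orientation. On a positive curve, adding a right-handed twist to the framing of $K_j$ raises $k$ by one. It multiplies $b_j(u)$ by the inverse full twist, which acts by $q^{-c(\lambda)}$. This agrees with (2).

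Reversing the orientation of the solid torus around $K_j$ mirrors $b_j(u)$. By (F4) it also multiplies the weight by $-1$ for each component of the closed braid, that is, by $(-1)^{d+\#\text{crossings}}$. Up to a sign absorbed in $\varepsilon^d$, the combined effect is the automorphism $T_i\mapsto-T_i^{-1}$. This exchanges $M_\lambda$ and $M_{\lambda'}$, again in agreement with (2). ∎

## 5. A model for a boundary crossing

Let $S$ be a compact bordered Riemann surface with distinct points $p_1,p_2\in\partial S$. Either $S$ is connected, or it has two components, one containing each point. Let $\hat S$ be its double. Choose disjoint charts $|x|<2$ at $p_1$ and $|y|<2$ at $p_2$, compatible with conjugation, in which $S$ is the upper half.

Put $E=\mathcal O(-p_1-p_2)$ and $N=E\oplus(E^{-1}\otimes\Omega)$ on $\hat S$. We regard $w$ as a function and $\zeta$ as a 1-form. Define fibre coordinates $(y,v)$ over the first chart and $(x,v)$ over the second by
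$$w=xy,\quad\zeta=-v\,\frac{dx}x\qquad\text{and}\qquad w=xy,\quad\zeta=v\,\frac{dy}y .$$
Choose conjugation-invariant metrics on $\hat S$ and on the two line bundles that are Euclidean in these coordinates.

Let $\tilde X_\epsilon=\{\|w\|,\|\zeta\|<\epsilon\}\subset N$. It contains two copies of the polydisc $\{|x|,|y|,|v|<\epsilon\}$. Identify them by the coordinates to obtain the plumbing $X_\epsilon$, and let $L$ be its real locus.

For small $\epsilon$, the form $dA+\frac i2\partial\bar\partial(\|w\|^2+\|\zeta\|^2)$ descends to a Kähler form for which $L$ is Lagrangian. The form $-dw\wedge d\zeta$ equals $dx\wedge dy\wedge dv$ in both charts, so it descends to a holomorphic volume form. It is real on $L$. Thus $L$ has Maslov class zero, and we orient $L$ by this form. Choose any spin structure.

Choose $\rho\ge0$ supported in the interior of $S$ outside the charts, and not identically zero on any component. Define $J_t$ by keeping the fibres and the projection holomorphic over $\operatorname{supp}\rho$, and declaring the holomorphic sections there to be the solutions of
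$$\bar\partial w=\rho\,\bar\zeta,\qquad\bar\partial\zeta=i\rho\,(\bar w+t)\,dA,\qquad t\in\mathbb R.\tag{4}$$
Elsewhere $J_t$ is the integrable structure. It is standard near $L$, and tame for small $\epsilon$ and $t$. Equation (4) says that $(w+t,\zeta)$ is annihilated by $D=\bar\partial-B_\rho$.

Let $S(r)$ be $S$ minus the half-discs $|x|<r$ and $|y|<r$. On a branched cover of $S(r)$, call the lifts of the two semicircles *$x$-arcs* and *$y$-arcs*. Let $\eta$ solve $D\eta=0$ on such a cover and be real over $\partial S$. Write $\eta_w,\eta_v$ for its $w$- and $v$-coordinates. Stokes' theorem gives
$$\mathsf E(\eta):=\int P(\eta)=\operatorname{Re}\int_{x\text{-arcs}}\eta_w\eta_v\,d\arg x-\operatorname{Re}\int_{y\text{-arcs}}\eta_w\eta_v\,d\arg y,\tag{5}$$
where each argument runs from $0$ to $\pi$.

**The crossing curve $G_t$.** On sections of $N|_S$ with real boundary values, $D$ has index $2\chi(S)+\deg\Omega_{\hat S}=0$. It is injective by (1), hence invertible. So (4) has a unique solution, of the form $t\sigma$. Let $G_t$ be its graph.

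Let $v_1,v_2$ be the $v$-coordinates of $\sigma$ at $p_1,p_2$. The function $\sigma_w$ vanishes at these points. Apply (5) to the nonzero solution $(\sigma_w+1,\sigma_\zeta)$ and let $r\to0$. By unique continuation its energy is positive, so
$$v_1-v_2>0.\tag{6}$$
The two branches of $G_t$ could meet only where $x,y=O(t)$. There their $v$-coordinates differ by $t(v_1-v_2)+O(t^2)$. So $G_t$ is embedded for small $t\ne0$.

**The glued curve $C_t$.** For small $t>0$, the equations $w=-t$, $\zeta=0$ define a smooth $J_t$-holomorphic curve. Let $C_t$ be its half on the side of $S$. In the charts,
$$C_t=\{xy=-t,\ v=0,\ \operatorname{Im}x\ge0\}.$$
Topologically it is $S$ with a band attached at $p_1$ and $p_2$. The coordinates $(w+t,\zeta)$ identify its normal bundle with $\mathcal O\oplus\Omega_{C_t}$, because $-dx/x=dy/y$ on $C_t$.

Both curves have normal operator $\bar\partial-B_\rho$ and real boundary conditions, so their components are elementary. They are also positive. Indeed, write $\zeta=f\,ds$ with $\tau=\partial_s$. Then $L$ is oriented by $-ds\wedge dw\wedge df$, and $\iota=w-if$ for a suitable metric.

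Let $\nu$ be any nowhere zero real section of $N|_{\partial S}$ that equals $\partial_v$ in both charts. Regard it as a vector field on $L$, and use the 4-chain swept out from $L$ in the directions $\pm i\nu$. Both curves then have linking number zero.

**Lemma 8.** *For small $t>0$, we have $\chi(C_t)=\chi(G_{-t})-1$ and $k(C_t)=k(G_{-t})+1$.*

*Proof.* The first equality is clear. Up to positive factors, $\iota(\nu)$ is the function $ix$ in the first chart and $-iy$ in the second. These are nowhere zero sections of $E$ over the two half-discs. On the neck of $C_t$ they are interpolated by $i(x-y)=i(x+t/x)$, which has exactly one zero, at $x=i\sqrt t$. Elsewhere the two curves can use the same section. ∎

The Lagrangian $L$ consists of the ball $L\cap\{|x|,|y|\le1\}$ with two handles attached, together with solid tori. We trivialise the handles by $\nu$. Draw the ball with $\partial_x+\partial_y$ pointing up and $\partial_v$ pointing towards the viewer. The left and right inputs are then $x=-1$ and $y=-1$. The left and right outputs are $y=1$ and $x=1$.

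In this picture, for $t>0$, the tangle of $\partial C_t$ is the identity. By (6), the tangle of $\partial G_{-t}$ is a negative crossing.

## 6. All curves in the model

**Definition 9.** A map $u$ to $(X_\epsilon,L)$ of class $d[S]$ is *layered* if there are $r\in(\epsilon,1)$ and $s\in\mathbb R$ such that:

* its boundary meets each of the discs $x=\pm r$, $y=\pm r$ in exactly $d$ smooth points of the domain, transversally and in the direction of increasing coordinate;
* $\operatorname{Re}v\ne s$ on $u^{-1}\{|x|,|y|\le r\}$;
* among the crossing points with $v>s$, there are more on $x=-r$ than on $y=r$.

This is an open condition. If $\partial u$ is embedded, it meets the ball $\{|x|,|y|\le r\}$ in a layered tangle.

**Proposition 10.** *Fix $d$ and $\chi_0$. There are $\epsilon,\Gamma>0$ such that, for $|t|\le\epsilon$, every $J_t$-holomorphic $u\in\mathcal M$ of class $d[S]$ in $X_\epsilon$ has these properties.*

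*(a) $|w|,\|\zeta\|\le\Gamma|t|$ along $u$.*

*(b) If $t>0$, then $u$ has image $C_t$ or is layered.*

*(c) If $t<0$, then $u$ has image $G_t$.*

*Proof.* Suppose not. Take $\epsilon_j\to0$, $|t_j|\le\epsilon_j$, and maps $u_j$ violating one of the statements with $\Gamma=j$. We pass to subsequences freely. Let $\Sigma_j$ be the normalisation of the nonconstant components of $u_j$. By stability, $\chi(\Sigma_j)\ge\chi_0$.

**Step 1: outer and inner parts.** Outside the plumbing polydisc, the projection to $\hat S$ is holomorphic. By the homology class, $u_j$ has degree $d$ over $S$ and degree $0$ over the other half of $\hat S$. No nonconstant component lies in a fibre. So for $r>\epsilon_j$, the part of $\Sigma_j$ outside $u_j^{-1}\{|x|,|y|<r\}$ is a $d$-fold branched cover of $S(r)$. By the Hopf lemma it is unbranched over $\partial S$.

For generic $r$, the *inner part* $I=u_j^{-1}\{|x|,|y|\le r\}$ is bounded by pieces of $\partial\Sigma_j$, by $d$ $x$-arcs and by $d$ $y$-arcs. Schwarz reflection gives the following maximum principle.

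> **(MP)** A nonconstant holomorphic function on a component of $I$ that is real on $\partial\Sigma_j$ attains its maximal modulus on the arcs.

In particular every component of $I$ contains an arc, so $\chi(I)\le2d$. If the outer cover has total ramification $b$, then
$$\chi(\Sigma_j)=d\chi(S)-b+\chi(I)-2d .$$
Hence $b\le d\chi(S)-\chi_0$, independently of $j$ and $r$.

Let $M_j$ be the maximum of $|w+t_j|$ and $\|\zeta\|$ on the part over $S(1)$. By (MP), applied to $xy+t_j$ and $v$, the same bound holds on all of $\Sigma_j$.

**Step 2: the inner components collapse.** Let $\mu_j>0$ be numbers with $M_j/\mu_j$ bounded. The number of branch values is bounded and $\epsilon_j\to0$. So we can choose $r_j\to0$ and $R_j\to\infty$ such that $[r_j/R_j,\,r_jR_j]\subset(\epsilon_j,1)$ and no branch value has $|x|$ or $|y|$ in this interval. We also choose $r_j$ so that no node of $u_j$ lies over the two semicircles of radius $r_j$.

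On each sheet over this range, $(w+t_j)/\mu_j$ and $v/\mu_j$ are bounded holomorphic functions of $\log(x/r_j)$ or $\log(y/r_j)$. They are defined on longer and longer strips and have real boundary values. By reflection and Liouville's theorem, they converge on each arc of radius $r_j$ to real constants.

Let $I_\alpha$ be the components of the inner part of radius $r_j$. We may assume that the index set, the number $m_\alpha$ of $x$-arcs of $I_\alpha$, and the number $n_\alpha$ of its $y$-arcs do not depend on $j$.

Let $f_j$ be either of the two functions above, and let $a_1,\dots,a_{2d}$ be its limits on the arcs. By (MP), $\prod_i(f_j-a_i)\to0$ uniformly on $I_\alpha$. Since $I_\alpha$ is connected, $f_j$ converges there to a single constant. So there are real numbers $W_\alpha,V_\alpha$ with
$$(w+t_j)/\mu_j\to W_\alpha,\qquad v/\mu_j\to V_\alpha\qquad\text{uniformly on }I_\alpha .$$

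**Step 3: boundary strands.** The strands of $\partial\Sigma_j$ enter $I_\alpha$ at $x=-r_j$ or $y=-r_j$, and leave at $x=r_j$ or $y=r_j$. This has two consequences.

(i) *If $m_\alpha\ne n_\alpha$, then $w$ vanishes somewhere on $I_\alpha$.* Suppose $w=xy$ does not vanish. A strand entering at $x=-r_j$ keeps $x<0$, so it leaves at $y=r_j$. This gives $m_\alpha\le n_\alpha$, and the reverse inequality follows in the same way.

(ii) *The function $w$ is not everywhere positive on $I_\alpha\cap\partial\Sigma_j$.* Otherwise a strand would enter in the quadrant $x,y<0$ and could never leave.

**Step 4: small energy implies small size.** Let $\eta_j$ be uniformly bounded solutions of $D\eta=0$ on the covers of $S(r_j)$, real over $\partial S$. We claim that if $\mathsf E(\eta_j)\to0$, then $\eta_j\to0$ uniformly over $S(1)$.

We may assume that the branch values converge to a finite set. Every other interior point of $S$ lies in a simply connected domain that meets $\{\rho>0\}$ and whose closure avoids this set and $\partial S$. By elliptic estimates, the $d$ branches of $\eta_j$ subconverge on this domain. The limits vanish where $\rho>0$, and therefore vanish identically by unique continuation.

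In a local holomorphic frame, let $e_j$ be the sum of $|\eta_j|^2$ over the $d$ sheets. It is continuous and bounded, and it tends to zero almost everywhere, hence in $L^1$. The equation has the form $\bar\partial\eta=A\bar\eta$ for a smooth matrix $A$, so
$$\partial\bar\partial\eta=(\partial A)\bar\eta+A\bar A\eta .$$
Thus $\Delta e_j$ is bounded below uniformly in $j$. This remains true across the branch values, since $e_j$ is continuous. It remains true across $\partial S$ by reflection in a real frame, since $A=0$ there.

The mean value inequality now bounds $e_j(p)$ by its average over a $\delta$-disc plus $O(\delta^2)$, uniformly in $p\in S(1)$. Let $j\to\infty$ and then $\delta\to0$. This proves the claim.

**Step 5: proof of (a) and (b).** If $M_j=0$, then $w=-t_j$ and $\zeta=0$ along $u_j$, so (a) and (b) hold.

Otherwise take $\mu_j=M_j$ and $\eta_j=(w+t_j,\zeta)/M_j$. This has size $1$ over $S(1)$. By Step 4 and (5),
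$$0<\lim\mathsf E(\eta_j)=\pi\sum_\alpha(m_\alpha-n_\alpha)W_\alpha V_\alpha .$$
So $m_\alpha\ne n_\alpha$ for some $\alpha$. By Step 3(i), every such $\alpha$ has the same value $W_\alpha=T:=\lim t_j/M_j$. Therefore
$$T\sum_\alpha(m_\alpha-n_\alpha)V_\alpha>0 .$$
In particular $T\ne0$. Thus $M_j=O(|t_j|)$, and (a) holds for large $j$.

If $t_j>0$, then $T>0$. Since $\sum(m_\alpha-n_\alpha)=0$,
$$0<\sum_\alpha(m_\alpha-n_\alpha)V_\alpha=\int_{\mathbb R}\ \sum_{V_\alpha>s}(m_\alpha-n_\alpha)\,ds .$$
Choose $s\notin\{V_\alpha\}$ at which the integrand is positive. For large $j$, the map $u_j$ is layered, with radius $r_j$ and level $M_js$. So (b) holds.

**Step 6: proof of (c).** Let $t_j<0$. By Step 5 we may take $\mu_j=|t_j|$. Put $U_\alpha=W_\alpha+1$, which is the limit of $w/\mu_j$ on $I_\alpha$. By Step 3, $U_\alpha\le0$, and $U_\alpha=0$ unless $m_\alpha=n_\alpha$.

Consider $\eta_j=\bigl((w,\zeta)-t_j\sigma\bigr)/\mu_j$, which solves $D\eta=0$. It tends to $(U_\alpha,V_\alpha+v_1)$ on the $x$-arcs of $I_\alpha$ and to $(U_\alpha,V_\alpha+v_2)$ on the $y$-arcs. By (5) and (6),
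$$0\le\lim\mathsf E(\eta_j)=\pi(v_1-v_2)\sum_\alpha m_\alpha U_\alpha\le0 .$$
By Step 4, $\eta_j\to0$ uniformly over $S(1)$.

Over $r_j\le|x|\le1$, the form $\operatorname{Im}(\eta_{j,v}^2\,dx/x)$ is closed and vanishes along $\partial\Sigma_j$. Its integrals over the arcs of radius $r_j$ and of radius $1$ are therefore equal. In the limit,
$$\sum_\alpha m_\alpha(V_\alpha+v_1)^2=0,\qquad\text{and likewise}\qquad\sum_\alpha n_\alpha(V_\alpha+v_2)^2=0 .$$
Since $v_1\ne v_2$, no $I_\alpha$ has both kinds of arcs.

If $n_\alpha=0$, then (MP) gives $|y|<\epsilon_j$ on $I_\alpha$, so $I_\alpha$ lifts to the first chart of $\tilde X_{\epsilon_j}$. If $m_\alpha=0$, it lifts to the second. Thus the map from $\Sigma_j$ lifts to $N$, and projects to a branched cover of $S$. By (1), the solution $(w,\zeta)-t_j\sigma$ vanishes. So (c) holds.

All three statements hold along a subsequence, contrary to the choice of $u_j$. ∎

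## 7. Proof of Theorem 1

**Proposition 11 (gluing).** *For small $t>0$, the element $Z_d(C_t)$ is obtained from $Z_d(G_{-t})$ by the following substitution in the tensor factors of the boundary circles through $p_1$ and $p_2$:*
$$W_\lambda\mapsto\kappa_\lambda\,W_\lambda\otimes W_\lambda\quad\text{(one circle)},\qquad W_\lambda\otimes W_\mu\mapsto\delta_{\lambda\mu}\,\kappa_\lambda\,W_\lambda\quad\text{(two circles)}.$$
*Moreover $\varepsilon(C_t)=-\varepsilon(G_{-t})$.*

*Proof.* In the one-circle case, each handle of $L$ joins an output block to the input block below it. Put $\operatorname{cl}(g\otimes g')=\hat g\otimes\hat g'$. In the two-circle case the handles exchange the blocks. Put $\operatorname{cl}(g\otimes g')=\widehat{gg'}$.

Since $\mathcal E$ is a bimodule map, $\varphi=\operatorname{cl}\circ\mathcal E$ is unchanged by sliding around the handles. Extend it by Lemma 5. On each solid torus component of $L$, extend $b\mapsto\hat b$ in the same way. Let $\Phi$ be the tensor product of these extensions. Its value on every link has coefficients in $R$.

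Fix $\chi_0$, take $\epsilon$ from Proposition 10, and let $t>0$ be small. By part (a), all curves with parameter in $[-t,t]$ stay in a compact subset of $X_\epsilon$: in the charts we have $\min(|x|,|y|)\le\sqrt{\Gamma t}$. So (F2) applies. The counts for $J_{-t}$ and $J_t$ have the same image under $\Phi$ modulo $\hbar^{1-\chi_0}$.

Consider first $J_t$. The covers of $C_t$ are open and closed by Lemma 6. The boundaries of their perturbations meet the ball in elements of $\mathcal H_d\otimes\mathcal H_d$, so $\Phi$ sends their contribution to $Z_d(C_t)$. All other curves are layered, by part (b), and so are their small perturbations. The parts of these boundaries in the handles only multiply the layered tangle by elements of $\mathcal H_d\otimes\mathcal H_d$. By Lemma 4, $\Phi$ kills them.

For $J_{-t}$, part (c) shows that the count is $Z_d(G_{-t})$, inserted along a link with one negative crossing in the ball.

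* In the one-circle case, $W_\lambda$ becomes the closure of $\beta^{-1}(e_\lambda\otimes1)$. By Lemma 3, its image is $\kappa_\lambda W_\lambda\otimes W_\lambda$.
* In the two-circle case, $W_\lambda\otimes W_\mu$ becomes the closure of $\beta^{-1}(e_\lambda\otimes e_\mu)$. By Lemma 3, its image vanishes unless $\lambda=\mu$. Write the flip in matrix units as $\sum E_{rs}\otimes E_{sr}$. For $\lambda=\mu$ the image is
$$\kappa_\lambda\sum_{r,s}\operatorname{tr}(E_{rs}e_\lambda E_{sr}e_\lambda)\,W_\lambda=\kappa_\lambda W_\lambda .$$

By §4, neither $Z_d(C_t)$ nor $Z_d(G_{-t})$ depends on the small number $t>0$. So we may let $\chi_0\to-\infty$. The statement about signs is the leading term of the case $d=1$, where $\kappa_\square=-z$. ∎

We now prove (2) by induction on $-\chi$. By Proposition 7, it is enough to treat one curve of each topological type.

**The disc.** Take $S$ to be two discs, and choose $\nu$ so that each component of $G_{-t}$ has $k=-1$. By Lemma 8, the disc $C_t$ also has $k=-1$. By Proposition 7, all three discs have the same value $\varepsilon^dZ_d=\sum A_\lambda W_\lambda$. Property (F3) and Proposition 11 give
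$$A_\lambda=q^{-c(\lambda)/2}H_\lambda\,A_\lambda^2\qquad\text{in }\mathbb Q((\hbar)).$$

The only degree $d$ cover of a disc with $\chi\ge d$ is the union of $d$ copies of the disc. It is regular, with automorphism group $S_d$. The boundaries of its perturbations are pure braids, and these equal $1$ in $\mathcal H_d/\hbar$. By (F4),
$$z^dA_\lambda\equiv\pm\frac{\operatorname{rank}M_\lambda}{d!}\pmod\hbar .$$
So $A_\lambda\ne0$, and therefore $A_\lambda=q^{c(\lambda)/2}/H_\lambda$. This is (2) for $\chi=1$ and $k=-1$.

**The inductive step.** A connected bordered surface other than the disc contains a non-separating properly embedded arc. It therefore has the topological type of $C_t$ for some connected $S$ whose Euler characteristic is larger by one. By induction, (2) holds for $G_{-t}$.

By Proposition 11, $\varepsilon(C_t)^dZ_d(C_t)$ again has the same partition on every boundary circle. Its coefficient at $\lambda$ is that of $\varepsilon(G_{-t})^dZ_d(G_{-t})$ multiplied by $q^{-c(\lambda)/2}H_\lambda$. By Lemma 8, in passing from $G_{-t}$ to $C_t$ the number $-\chi$ increases by $1$, and $k+\chi/2$ increases by $\frac12$. The coefficient in (2) therefore changes by the same factor. So (2) holds for $C_t$, and Theorem 1 is proved. ∎
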